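\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\mah}{\mathfrak m}
\newcommand{\Mbar}{\overline M}
\newcommand{\Qbar}{\overline{\BQ}}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tor}{tor}

\begin{document}
\title[Homological eigenvalues in all dimensions]{Homological eigenvalues of monodromies of hyperbolic manifolds in all dimensions}
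\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an orientable finite-volume hyperbolic manifold, of any dimension, that fibers over the circle. We prove that the monodromy lifts to a finite cover of the fiber on whose homology it has an eigenvalue off the unit circle. In dimension three this is a conjecture of McMullen, proved by Hadari and by Liu. The cover can be taken to be a congruence cover of prime power level. We prove a similar statement for epimorphisms $\pi_1(M)\to\BZ$ with kernel of type $FP(\BQ)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a compact manifold and let $f:F\to F$ be a homeomorphism. The eigenvalues of $f$ on $H_*(F;\BC)$ are its most accessible invariants, but they can miss its dynamics entirely. For example, many pseudo-Anosov maps act trivially on homology. One sees more by lifting $f$ to the finite covers of $F$.

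McMullen \cite{Mcm} asked whether every pseudo-Anosov map of a surface has a lift with a homological eigenvalue off the unit circle. Hadari \cite{Had} proved this for surfaces with boundary, using train tracks and solvable covers. Liu \cite{Liu} proved it for all surfaces, using Markov partitions and the virtual specialness of hyperbolic $3$-manifold groups.

By Thurston's theorem, a mapping class of a surface of negative Euler characteristic is pseudo-Anosov exactly when its mapping torus is hyperbolic. In this form the hypothesis makes sense in every dimension, and it is no longer empty above dimension three. Italiano, Martelli and Migliorini \cite{IMM} constructed fibered hyperbolic $5$-manifolds, and Guo \cite{Guo} found infinitely many commensurability classes of fibered hyperbolic $7$-manifolds. Martelli \cite{Mar} described the monodromy of one example, but it is not known how much of the theory of pseudo-Anosov maps holds in general. In particular, McMullen's question arises again.

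\begin{question}\label{question}
Suppose that the mapping torus of $f$ is a finite-volume hyperbolic manifold. Does some lift of $f$ to a finite cover of $F$ have a homological eigenvalue off the unit circle?
\end{question}

The proofs for surfaces do not apply. No train tracks or Markov partitions are available for a general monodromy, and hyperbolic manifolds of higher dimension are not known in general to be virtually special.

We answer Question \ref{question} using congruence covers. Throughout the paper $M$ is a connected, orientable, complete hyperbolic manifold of finite volume and dimension at least three, and $\Gamma=\pi_1(M)$. We write $\Mbar$ for the compact manifold obtained by truncating the cusps, and we say that $M$ \emph{fibers} if $\Mbar$ fibers over the circle with connected fiber. By local rigidity \cite{Weil,GR}, we can conjugate $\Gamma$ in $\mathrm{SO}_0(\dim M,1)$ so that its matrix entries lie in a number field $K$. These entries are integral at all but finitely many primes $\fp$ of $K$. For such a prime, set
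$$\Gamma_n=\{g\in\Gamma \mid g\equiv 1 \bmod \fp^n\},\qquad Q_n=\Gamma/\Gamma_n .$$

\begin{theorem}\label{theorem1}
Suppose that $M$ fibers, with fiber $F$ and monodromy $f$. For all but finitely many primes $\fp$ there is an $n$ with the following property. If $F_n\to F$ is the finite regular cover corresponding to $\pi_1(F)\cap\Gamma_n$, then $f$ lifts to a map of $F_n$ that has an eigenvalue off the unit circle on $H_*(F_n;\BC)$.
\end{theorem}

A homological substitute for a fibration is enough for most of the argument. Recall that a group $\pi$ is of type $FP(\BQ)$ if $\BQ$ has a finite resolution by finitely generated projective $\BQ[\pi]$-modules.

\begin{theorem}\label{theorem2}
Let $\varphi:\Gamma\to\BZ$ be an epimorphism whose kernel $\pi$ is of type $FP(\BQ)$, and let $t\in\varphi^{-1}(1)$. For all but finitely many primes $\fp$ there is an $n$ such that conjugation by $t$ has an eigenvalue on $H_*(\pi\cap\Gamma_n;\BC)$ that is not a root of unity. Consequently $M$ has a finite cover $M'$ whose $k$-fold cyclic covers $M'_k$ dual to $\varphi$ satisfy
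$$\limsup_{k\to\infty}\frac1k\log|H_*(M'_k;\BZ)_{\mathrm{tors}}|>0 .$$
\end{theorem}

Theorem \ref{theorem2} has examples, both closed and cusped, in every odd dimension. By work of Kielak \cite{Kie} and Fisher \cite{Fis}, every odd-dimensional arithmetic hyperbolic manifold of simplest type has a finite cover that satisfies its hypothesis; see also \cite{Chen}. For the relation between homological eigenvalues and Mahler measures in dimension three, see \cite{Sun}.

Both theorems follow from a statement about twisted cohomology. Given a finite-dimensional complex representation $E$ of $\Gamma$ and $\alpha\in\BC^\times$, let
$$e_E(\alpha)=\sum_i(-1)^i\big(\text{multiplicity of $\alpha$ as an eigenvalue of $t$ on }H^i(\pi;E)\big).$$

\begin{theorem}\label{theorem3}
Let $\varphi$, $\pi$ and $t$ be as in Theorem \ref{theorem2}. For all but finitely many primes $\fp$ there exist an $n$, an irreducible representation $W$ of $Q_n$, and a number $\alpha$ that is not a root of unity, such that $e_W(\alpha)\neq0$.
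\end{theorem}

\begin{remark}
In dimension three, Theorem \ref{theorem1} recovers the pseudo-Anosov case of the theorems of Hadari and Liu, and adds that a congruence cover suffices. For closed surfaces the proof is very short (Remark \ref{surfaces}). Our argument gives no bound on $n$, and in higher dimensions it does not identify the degree in which the eigenvalue occurs.
\end{remark}

\subsection{Strategy and organization of the proof}
The action of $t$ on cochains is given by matrices over $\BQ[\Gamma]$. As in \cite{Had} and \cite{Liu}, we study the eigenvalues of their specializations through the traces of their powers. We set this up in Section \ref{matrices}.

Suppose that Theorem \ref{theorem3} fails. In Section \ref{tower} we show that the orders of the roots of unity that occur in the congruence tower involve only finitely many primes. A single Galois automorphism therefore raises all of them to the $k$-th power. This gives an identity between traces at every level of the tower, and the identity passes to algebraic representations $V$ of the ambient Lie group by $\fp$-adic continuity. It forces the Mahler measure of the monodromy, twisted by $V$, to be proportional to the sum $S(V)$ of the positive weights of $V$.

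In Section \ref{torsion} we show that these Mahler measures, suitably normalized, compute the $L^2$-torsion of $M$ twisted by $V$. The work here lies in the cusps. The $L^2$-torsion is known explicitly, and in Section \ref{proofs} we compare it with $S(V)$ along two rays of highest weights to reach a contradiction.

\section{The monodromy matrices and their specializations}\label{matrices}

From now on $\varphi$, $\pi$ and $t$ are as in Theorem \ref{theorem2}. The Wang sequence gives $\chi(M)=0$, so by the Gauss--Bonnet theorem $\dim M=2m+1$ for some $m\geq1$. Set $G=\mathrm{SO}_0(2m+1,1)$.

\subsection{The monodromy matrices}
Let $P_*$ be a finite resolution of $\BQ$ by finitely generated projective left $\BQ[\pi]$-modules. Choose a chain map $\tau:P_*\to P_*$ that lifts the identity of $\BQ$ and satisfies $\tau(\gamma c)=(t^{-1}\gamma t)\tau(c)$ for $\gamma\in\pi$. For any representation $E$ of $\Gamma$, the action of $t$ on $H^*(\pi;E)$ is induced by the map
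$$(t\cdot x)(c)=t\,x(\tau c),\qquad x\in\Hom_\pi(P_*,E).$$

Choose complements $P'_i$ such that $C_i=P_i\oplus P'_i$ is free of finite rank $b_i$, with $P'_i=0$ when $P_i=0$. Extend the differential and $\tau$ by zero on the $P'_i$. Choose a basis $(c_a)$ of $C_i$ and write $\tau c_a=\sum_bA_{ab}c_b$.

\begin{definition}
The $i$-th \emph{monodromy matrix} is $T_i=(tA_{ab})\in M_{b_i}(\BQ[\Gamma])$. Its \emph{specialization} $E(T_i)$ is the operator on $E^{b_i}$ obtained by applying the representation $E$ to each entry. For $j\geq1$ we set
$$\mu_j=\sum_i(-1)^i\trace(T_i^j)=\sum_{g\in\Gamma}a_j(g)\,g\ \in\BQ[\Gamma].$$
\end{definition}

The element $\mu_j$ is a form of the Reidemeister trace of fixed point theory (see \cite{Jiang}). We write $\chi_E$ for the character of $E$, extended linearly to $\BQ[\Gamma]$.

\begin{lemma}\label{trace}\textup{(The trace lemma)}
For every finite-dimensional representation $E$ and every $\alpha\neq0$, the number $e_E(\alpha)$ is the alternating sum of the multiplicities of $\alpha$ as an eigenvalue of the $E(T_i)$. In particular,
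$$\chi_E(\mu_j)=\sum_\alpha e_E(\alpha)\,\alpha^j\qquad\text{for all }j\geq1 .$$
\end{lemma}

\begin{proof}
We have $E^{b_i}=\Hom_\pi(P_i,E)\oplus\Hom_\pi(P_i',E)$. The operator $E(T_i)$ acts as $t$ on the first summand and as zero on the second. So the generalized $\alpha$-eigenspaces form a direct summand of the complex $\Hom_\pi(P_*,E)$. Its Euler characteristic is $e_E(\alpha)$.
\end{proof}

\subsection{Good primes}
The same construction applied to $t^{-1}$ gives matrices $T_i'$.

\begin{definition}
A prime $\fp$ of $K$, lying over the rational prime $p$, is \emph{good} if the entries of all elements of $\Gamma$ are $\fp$-integral and $p$ divides no denominator of a coefficient of any $T_i$ or $T_i'$.
\end{definition}

All but finitely many primes are good, and we fix a good prime $\fp$. The groups $\Gamma_n$ are nested and have trivial intersection, and $\Gamma_1/\Gamma_n$ is a $p$-group. Extend the $\fp$-adic absolute value $|\cdot|_\fp$ to $\Qbar\subset\BC$, and let $\CO\subset\Qbar$ be its valuation ring. Set
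$$\Omega=\{z\in\Qbar \mid |z-1|_\fp\leq|p|_\fp^2\}.$$
This is a multiplicative group. It is torsion free, because a root of unity $\zeta\neq1$ satisfies $|\zeta-1|_\fp\geq|p|_\fp$. Every unit of $\CO$ has a positive power in $\Omega$.

\begin{observation}\label{units}
Suppose that $E$ is given by matrices over $\CO$ and that $e_E(\alpha)\neq0$. Then $\alpha$ is an eigenvalue of some $E(T_i)$, and $\alpha^{-1}$ is an eigenvalue of some $E(T_i')$. Hence $\alpha$ is a unit of $\CO$.
\end{observation}

\subsection{Algebraic representations}
Given integers $\lambda_0\geq\dots\geq\lambda_m\geq0$, let $V_\lambda$ be the irreducible algebraic representation of $G$ with highest weight $\lambda=(\lambda_0,\dots,\lambda_m)$. It is a subrepresentation, defined over $\BQ(\sqrt{-1})$, of a tensor power of the standard representation. Intersecting it with the standard lattice gives a basis in which the entries of $V_\lambda(g)$ are polynomials in the entries of $g$ with coefficients in $\CO$.

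Fix $n_0$ such that $\fp^{n_0}\CO\subset p^2\CO$. If $g\in\Gamma_{n_0}$ then $V_\lambda(g)\equiv1\bmod p^2$, so all eigenvalues of $V_\lambda(g)$ lie in $\Omega$.

Let $H$ be an element of the Lie algebra of $G$ that generates unit speed translation along a geodesic. Its eigenvalues on $V_\lambda$, which we call the \emph{weights} of $V_\lambda$, are integers in $[-\lambda_0,\lambda_0]$ and are symmetric about $0$.

\begin{definition}
For $V=V_\lambda$, let $S(V)$ be the sum of the positive weights of $V$, counted with multiplicity. For any $E$, the \emph{Mahler measure} of the monodromy twisted by $E$ is
$$\mah(E)=\sum_\alpha e_E(\alpha)\log^+|\alpha| .$$
\end{definition}

Let $\ell(g)\geq0$ be the translation length of $g\in G$. The hyperbolic part of the Jordan decomposition of $g$ is conjugate to $\exp(\ell(g)H)$. Therefore
\begin{equation}\label{length}
\sum_{\beta}\log^+|\beta|=\ell(g)\,S(V),
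\end{equation}
where $\beta$ runs over the eigenvalues of $V(g)$ with multiplicity.

\section{Roots of unity in a congruence tower}\label{tower}

\begin{definition}
The prime $\fp$ is \emph{cyclotomic} if, for every $n$ and every irreducible representation $W$ of $Q_n$, every $\alpha$ with $e_W(\alpha)\neq0$ is a root of unity.
\end{definition}

We will prove Theorem \ref{theorem3} by showing that no good prime is cyclotomic. In this section we work out what would follow if $\fp$ were.

\subsection{The power lemma}
Let $\psi_k:\BQ[\Gamma]\to\BQ[\Gamma]$ be the linear map that sends each $g\in\Gamma$ to $g^k$. Comparing a group ring trace with its images under power maps is a familiar device in the study of idempotents; see Bass \cite{Bass}.

\begin{lemma}\label{power}\textup{(The power lemma)}
Suppose that $\fp$ is cyclotomic. There is a multiple $N$ of $p\,|Q_1|$ such that
$$\chi_E(\mu_{jk})=\chi_E(\psi_k\mu_j)$$
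for all $j,k\geq1$ with $k$ coprime to $N$, and all $E$ of the form $V_\lambda\otimes\BC[Q_n]$.
\end{lemma}

\begin{proof}
Since $\Gamma_1/\Gamma_n$ is a $p$-group, its regular representation over $\BF_p$ has a filtration whose quotients are trivial modules. Inducing to $Q_n$, we get a filtration of $\BF_p[Q_n]$ by $\Gamma$-submodules with all quotients isomorphic to $\BF_p[Q_1]$. So the characteristic polynomial of $T_i$ on $\BF_p[Q_n]^{b_i}$ is a power of its characteristic polynomial on $\BF_p[Q_1]^{b_i}$. Let $\BF_q$ be a finite field over which the latter polynomials split. It does not depend on $n$.

Let $W$ be an irreducible representation of some $Q_n$, and suppose $e_W(\alpha)\neq0$. By Lemma \ref{trace}, the root of unity $\alpha$ is an eigenvalue of some $T_i$ on $\BC[Q_n]^{b_i}$. Its image in the residue field of $\CO$ therefore lies in $\BF_q^\times$. Thus $\alpha^{q-1}$ is a root of unity that reduces to $1$, and its order is a power of $p$.

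Set $N=p(q-1)|Q_1|$. The orders of all these numbers $\alpha$, and the orders of all the groups $Q_n$, divide powers of $N$. Given $k$ coprime to $N$, choose $\sigma\in\mathrm{Gal}(\Qbar/\BQ)$ such that $\sigma(\zeta)=\zeta^k$ for every root of unity $\zeta$ whose order divides a power of $N$. Then $\sigma(\chi_W(g))=\chi_W(g^k)$ for all $g$. The coefficients of $\mu_j$ are rational, so Lemma \ref{trace} gives
$$\chi_W(\psi_k\mu_j)=\sigma\big(\chi_W(\mu_j)\big)=\sum_\alpha e_W(\alpha)\alpha^{jk}=\chi_W(\mu_{jk}).$$

Let $\delta=\mu_{jk}-\psi_k\mu_j$. The irreducible characters of $Q_n$ span its class functions. Hence the coefficients of $\delta$ sum to zero over the preimage of each conjugacy class of each $Q_n$. Call two elements of $\Gamma$ \emph{equivalent} if their images are conjugate in every $Q_n$. On the finite support of $\delta$, equivalence agrees with conjugacy in a single sufficiently large $Q_n$. So the coefficients of $\delta$ sum to zero over each equivalence class.

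It remains to check that $\chi_E$ is constant on equivalence classes. This is clear for the character of $\BC[Q_n]$. If $g$ and $h$ are equivalent, then $\chi_{V_\lambda}(g)\equiv\chi_{V_\lambda}(h)\bmod\fp^s\CO$ for every $s$, so these two numbers are equal. Thus $\chi_E(\delta)=0$.
\end{proof}

\subsection{The spectrum lemma and the proportionality lemma}

\begin{lemma}\label{spectrum}\textup{(The spectrum lemma)}
Suppose that $\fp$ is cyclotomic. Let $V=V_\lambda$, $n\geq n_0$ and $E=V\otimes\BC[Q_n]$. For every sufficiently divisible $j$, the following identity holds in the group ring $\BQ[\Omega]$:
\begin{equation}\label{spec}
\sum_\alpha e_E(\alpha)\,[\alpha^j]=|Q_n|\sum_{g\in\Gamma_n}a_j(g)\sum_{\beta}[\beta].
\end{equation}
Here $\beta$ runs over the eigenvalues of $V(g)$ with multiplicity.
\end{lemma}

\begin{proof}
By Observation \ref{units}, for sufficiently divisible $j$ we have $\alpha^j\in\Omega$ whenever $e_E(\alpha)\neq0$. The numbers $\beta$ lie in $\Omega$ because $n\geq n_0$. Write the difference of the two sides of \eqref{spec} as $\sum_{z\in\Omega}c_z[z]$.

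Let $k=1+sN$ with $s\geq0$. Since $k$ is coprime to $|Q_n|$, we have $g^k\in\Gamma_n$ if and only if $g\in\Gamma_n$. Lemmas \ref{trace} and \ref{power} now give
$$\sum_\alpha e_E(\alpha)\alpha^{jk}=\chi_E(\psi_k\mu_j)=|Q_n|\sum_{g\in\Gamma_n}a_j(g)\sum_\beta\beta^k .$$
In other words, $\sum_z c_z\,z\,(z^N)^s=0$ for all $s\geq0$. The numbers $z^N$ are distinct, because $\Omega$ is torsion free. By the Vandermonde determinant, every $c_z$ is zero.
\end{proof}

\begin{lemma}\label{proportional}\textup{(The proportionality lemma)}
Suppose that $\fp$ is cyclotomic. For each $n\geq n_0$ there is a real number $\kappa_n$ such that, for every $\lambda\neq0$,
$$\frac{\mah(V_\lambda\otimes\BC[Q_n])}{|Q_n|}=\kappa_n\,S(V_\lambda).$$
\end{lemma}

\begin{proof}
Apply the linear map $[z]\mapsto\log^+|z|$ to \eqref{spec} and use \eqref{length}. For sufficiently divisible $j$ we get
$$\frac{\mah(V_\lambda\otimes\BC[Q_n])}{|Q_n|\,S(V_\lambda)}=\frac1j\sum_{g\in\Gamma_n}a_j(g)\,\ell(g).$$
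Any two highest weights admit a common $j$, so the left-hand side does not depend on $\lambda$.
\end{proof}

\begin{remark}\label{surfaces}
For a closed fibered $3$-manifold we can stop here. Take $V=V_{(1,1)}$, the three-dimensional adjoint representation of $\mathrm{PSL}_2(\BC)$. Every finite cover of $M$ is acyclic with coefficients in $V$, by Weil's rigidity theorem and Poincar\'e duality. By the Wang sequence, no $\alpha$ in \eqref{spec} is a root of unity, so $[1]$ has coefficient zero on the left. Each $g$ on the right is loxodromic, so $V(g)$ has the eigenvalue $1$ exactly once. Hence $\sum_{g\in\Gamma_n}a_j(g)=0$. Summing all the coefficients in \eqref{spec} now gives $3|Q_n|\chi(F)=0$, which is false.
\end{remark}

\section{Mahler measures and $L^2$-torsion}\label{torsion}

In this section $\fp$ is any good prime. We fix $V=V_\lambda$ with $\lambda_m\geq1$. This condition says that $V$ is not isomorphic to its twist by the Cartan involution. We give $V$ an admissible inner product, that is, one invariant under the compact real form of $G$. This determines a metric on the associated flat bundle over $M$.

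The letter $U$ denotes a finite-dimensional unitary representation of $\Gamma$. Constants denoted by $C$ may depend on $M$, $\varphi$ and $V$, but never on $U$. For $\omega\in S^1$, let $U_{n,\omega}$ be the tensor product of $\BC[Q_n]$ with the character $g\mapsto\omega^{\varphi(g)}$. Integrals over $S^1$ use the Haar probability measure.

\subsection{Torsion}
Choose a smooth triangulation of $M$ in which $\Mbar$ is a finite subcomplex. Lift each simplex of $\Mbar$ to the universal cover, keeping the lifts of the simplices of each boundary component in one horosphere. This identifies $C^i(\Mbar;V\otimes U)$ with a direct sum of copies of $V\otimes U$, and so gives it an inner product. The coboundary $d$ and the Laplacians $\Delta_i=dd^*+d^*d$ are obtained by applying $U$ to fixed matrices over $\BC[\Gamma]$. In particular their norms are at most $C$. When the complex is acyclic, its logarithmic Reidemeister torsion is
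$$\tor(V\otimes U)=\frac12\sum_i(-1)^{i+1}\,i\,\log\det\Delta_i .$$

Let $\nu_i$ be the spectral measure, with respect to the von Neumann trace, of the matrix $\Delta_i$ acting by the regular representation $\ell^2(\Gamma)$. The \emph{$L^2$-torsion of $M$ twisted by $V$} is
$$\tor^{(2)}(V)=\frac12\sum_i(-1)^{i+1}\,i\int\log x\,d\nu_i(x).$$
The convergence of these integrals is part of Lemma \ref{approx} below. The next lemma is a version of Milnor's formula for infinite cyclic covers \cite{Mil}.

\begin{lemma}\label{milnor}
There is a real number $r$, independent of $V$ and $n$, such that
$$\int_{S^1}\tor(V\otimes U_{n,\omega})\,d\omega=\mah(V\otimes\BC[Q_n])+r\,|Q_n|\dim V .$$
\end{lemma}

\begin{proof}
Define a $\Gamma$-linear chain map $\Theta$ of $\BQ[\Gamma]\otimes_\pi C_*$ by $\Theta(g\otimes c)=gt\otimes\tau c$. On the summand coming from $P_*$ it lifts multiplication by $t$ on $\BQ[\Gamma/\pi]$, and on the summand coming from $P'_*$ it is zero. So the mapping cone of $1-\Theta$ is a finite based free resolution of $\BQ$ over $\BQ[\Gamma]$.

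Let $E=V\otimes\BC[Q_n]$. Every group element occurring in $T_i$ has $\varphi$-value $1$. So, for all but finitely many $\omega$, the cochain complex of the cone with coefficients in $V\otimes U_{n,\omega}$ is acyclic, with torsion
$$\sum_i(-1)^i\log|\det(1-\omega E(T_i))| .$$
By Jensen's formula and Lemma \ref{trace}, the integral of this function is $\mah(E)$.

The rational chain complex of the universal cover of $\Mbar$ is another finite based free resolution of $\BQ$. The two resolutions are homotopy equivalent, and the equivalence has a Whitehead torsion in $K_1(\BQ[\Gamma])$. The Farrell--Jones conjecture holds for lattices in connected Lie groups \cite{KLR}. Since $\Gamma$ is torsion free, it implies that every element of $K_1(\BQ[\Gamma])$ is represented by a unit $cg$ with $c\in\BQ^\times$ and $g\in\Gamma$. The determinant of $g$ on $V\otimes U$ has modulus one. So the two torsions differ by $\pm\dim(V\otimes U)\log|c|$, with a sign that does not depend on the coefficients.
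\end{proof}

\subsection{The interior lemma and the cusp lemma}
We use the following spectral gap.

\begin{theorem}\label{gap}\textup{(Bergeron--Venkatesh)}
There is a $c>0$ such that, for every $U$, the Hodge Laplacian $\square$ on square integrable forms on $M$ with values in $V\otimes U$ satisfies $\square\geq c$.
\end{theorem}

The paper \cite{BV} is concerned with closed manifolds, but this statement does not use compactness. By Kuga's lemma, $\square$ is the difference between the Casimir operators of $V$ and of the unitary representation of $G$ induced from $U$. The proof of \cite[Lemma 4.1]{BV} bounds this difference below by a positive constant for every irreducible unitary representation of $G$ that can contribute to $V$-valued forms.

\begin{lemma}\label{interior}\textup{(The interior lemma)}
Suppose that $x\in C^i(\Mbar;V\otimes U)$ vanishes on $\partial\Mbar$. Then $x=dy+z$ for cochains $y,z$ on $\Mbar$ with $\|y\|\leq C\|x\|$ and $\|z\|\leq C\|dx\|$.
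\end{lemma}

\begin{proof}
Extend $x$ by zero to $M$. This commutes with $d$, because $x$ vanishes on $\partial\Mbar$. Let $\theta$ be the Whitney form of $x$, defined using a smooth partition of unity subordinate to the open stars of the vertices \cite[Chapter IV]{Whi}. Then $\theta$ is a smooth form supported in $\Mbar$, integrating it over simplices returns $x$, and $d\theta$ is the Whitney form of $dx$. Each Sobolev norm of $\theta$ is at most $C\|x\|$, and each Sobolev norm of $d\theta$ is at most $C\|dx\|$.

Since $M$ is complete, Theorem \ref{gap} gives
$$\theta=d\xi+\xi',\qquad\xi=d^*\square^{-1}\theta,\qquad\xi'=d^*\square^{-1}d\theta,$$
with $\|\xi\|_{L^2}\leq C\|x\|$ and $\|\xi'\|_{L^2}\leq C\|dx\|$. We have $\square\xi=d^*\theta$ and $\square\xi'=d^*d\theta$. By interior elliptic estimates, $\xi$ and $\xi'$ are smooth and
$$\sup_{\Mbar}|\xi|\leq C\|x\|,\qquad\sup_{\Mbar}|\xi'|\leq C\|dx\| .$$
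These constants are independent of $U$. Indeed, in a local parallel orthonormal frame for $U$, the operator $\square$ is a direct sum of copies of the Laplacian for $V$, and we can sum the squares of the estimates for the components. Now let $y$ and $z$ be the cochains obtained by integrating $\xi$ and $\xi'$ over the simplices of $\Mbar$.
\end{proof}

Let $B$ be a component of $\partial\Mbar$. It is a closed flat manifold. Let $\Gamma_B<\Gamma$ be the stabilizer of the horosphere chosen above.

\begin{observation}\label{central}
The group $\Gamma_B$ has a central unipotent element $u_B$ with $\varphi(u_B)\neq0$. To see this, first suppose that $\varphi(\Gamma_B)=0$. Then the infinite cyclic cover $X$ of $\Mbar$ has infinitely many closed boundary components. Since $X$ is connected, orientable and noncompact, their classes are independent in $H_{2m}(X;\BQ)=H_{2m}(\pi;\BQ)$. This is impossible, as $\pi$ is of type $FP(\BQ)$. So $\varphi$ is nonzero on some element $v$ of the translation lattice $\Lambda$ of $\Gamma_B$. Take $u_B=\prod_{h\in\Gamma_B/\Lambda}hvh^{-1}$.
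\end{observation}

For $0<\eta\leq1$, let $U_B(\eta)\subset U$ be the sum of the eigenspaces of $U(u_B)$ for the eigenvalues $\zeta$ with $|\zeta-1|>\eta$. It is a $\Gamma_B$-submodule, because $u_B$ is central. Set $D=\dim V$.

\begin{lemma}\label{cusp}\textup{(The cusp lemma)}
Every $x\in C^i(B;V\otimes U_B(\eta))$ can be written as $x=dy+z$ for cochains $y,z$ on $B$ with $\|y\|\leq C\eta^{-D}\|x\|$ and $\|z\|\leq C\eta^{-D}\|dx\|$.
\end{lemma}

\begin{proof}
The chain complex of the universal cover of $B$ is a free resolution of $\BZ$ over $\BZ[\Gamma_B]$. Multiplication by $u_B-1$ is a $\Gamma_B$-linear chain map that lifts zero, so it is null-homotopic. On cochains we get $u_B-1=dh+hd$. Here $u_B$ acts on the coefficients, and $h$ is the specialization of a fixed matrix over $\BZ[\Gamma_B]$. In particular $\|h\|\leq C$.

Write $V(u_B)=1+R$, so that $R^D=0$. For $|\zeta|=1$ and $|\zeta-1|>\eta$, the operator
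$$(\zeta V(u_B)-1)^{-1}=\sum_{s=0}^{D-1}\frac{(-\zeta R)^s}{(\zeta-1)^{s+1}}$$
has norm at most $C\eta^{-D}$. The eigenspaces of $U(u_B)$ are orthogonal, so $u_B-1$ has an inverse $J$ on $V\otimes U_B(\eta)$ of norm at most $C\eta^{-D}$. This inverse commutes with $\Gamma_B$, and hence with $d$. Take $y=hJx$ and $z=hJ\,dx$.
\end{proof}

\subsection{The approximation lemma}
Define a measure $\nu_{i,n}$ on $[0,\infty)$ as follows. Take the counting measure of the eigenvalues of $\Delta_i$ on $C^i(\Mbar;V\otimes U_{n,\omega})$, divide it by $|Q_n|$, and integrate over $\omega$.

\begin{lemma}\label{small}\textup{(The small eigenvalue lemma)}
For all $n$ and all $\varepsilon>0$ we have $\nu_{i,n}([0,\varepsilon^2])\leq C\varepsilon^{1/D}$.
\end{lemma}

\begin{proof}
The total mass of $\nu_{i,n}$ is independent of $n$, so we may assume that $\varepsilon$ is small. Let $Y\subset C^i(\Mbar;V\otimes U)$ be the span of the eigenvectors of $\Delta_i$ with eigenvalue at most $\varepsilon^2$. Suppose that $x\in Y$ is a unit vector whose restriction to each boundary component $B$ lies in $C^i(B;V\otimes U_B(\eta))$. Note that $\|dx\|\leq\varepsilon$ and $\|d^*x\|\leq\varepsilon$.

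Apply Lemma \ref{cusp} on each boundary component, and extend the resulting cochains by zero to cochains $y_0,z_0$ on $\Mbar$. Then $x'=x-dy_0-z_0$ vanishes on $\partial\Mbar$, and
$$\|y_0\|,\ \|x'\|\leq C\eta^{-D},\qquad\|z_0\|,\ \|dx'\|\leq C\eta^{-D}\varepsilon .$$
Applying Lemma \ref{interior} to $x'$, we get $x=dy+z$ with $\|y\|\leq C_0\eta^{-D}$ and $\|z\|\leq C_0\eta^{-D}\varepsilon$, where $C_0$ is independent of $U$, $\eta$ and $\varepsilon$. Therefore
$$1=\langle d^*x,y\rangle+\langle x,z\rangle\leq2C_0\eta^{-D}\varepsilon .$$

Take $\eta=(3C_0\varepsilon)^{1/D}$. Then no such $x$ exists, and so
$$\dim Y\leq C\sum_B\big(\dim U-\dim U_B(\eta)\big).$$
Now let $U=U_{n,\omega}$. The $|Q_n|$ eigenvalues of $U(u_B)$ have the form $\zeta\,\omega^{\varphi(u_B)}$, with $\zeta$ independent of $\omega$. Since $\varphi(u_B)\neq0$, each of them lies within $\eta$ of $1$ for a set of $\omega$ of measure at most $\eta$. So the integral of $\dim Y$ over $\omega$ is at most $C\eta\,|Q_n|$.
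\end{proof}

We can now pass to the limit by L\"uck's method \cite{Luck}.

\begin{lemma}\label{approx}\textup{(The approximation lemma)}
For every $V=V_\lambda$ with $\lambda_m\geq1$, the integrals defining $\tor^{(2)}(V)$ converge, and
$$\tor^{(2)}(V)=r\dim V+\lim_{n\to\infty}\frac{\mah(V\otimes\BC[Q_n])}{|Q_n|}.$$
\end{lemma}

\begin{proof}
The measures $\nu_{i,n}$ and $\nu_i$ are supported in a fixed bounded interval. The $s$-th moment of $\nu_{i,n}$ is the sum of the coefficients of $\trace(\Delta_i^s)\in\BC[\Gamma]$ over $\pi\cap\Gamma_n$. For large $n$ this is the coefficient of the identity, which is the $s$-th moment of $\nu_i$. Hence $\nu_{i,n}\to\nu_i$ weakly.

The bound of Lemma \ref{small} passes to $\nu_i$, and it makes $\log x$ uniformly integrable with respect to all of these measures. So $\int\log x\,d\nu_{i,n}\to\int\log x\,d\nu_i$. This means that
$$\frac1{|Q_n|}\int_{S^1}\tor(V\otimes U_{n,\omega})\,d\omega\longrightarrow\tor^{(2)}(V),$$
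and Lemma \ref{milnor} completes the proof.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\subsection{Two rays of highest weights}
Given $\lambda$, set $l_k=\lambda_k+m-k$ for $0\leq k\leq m$, and define
$$L_k(x)=\prod_{j\neq k}\frac{x^2-l_j^2}{l_k^2-l_j^2},\qquad I(\lambda)=\sum_{k=0}^m\int_0^{l_k}L_k(x)\,dx .$$

\begin{theorem}\label{formula}\textup{(Bergeron--Venkatesh, M\"uller--Pfaff, Wa{\ss}ermann)}
There is a constant $c_m\neq0$, depending only on $m$, such that whenever $\lambda_m\geq1$,
$$\tor^{(2)}(V_\lambda)=c_m\operatorname{vol}(M)\,\dim V_\lambda\cdot I(\lambda).$$
\end{theorem}

This combines two results. Wa{\ss}ermann \cite{Was} proved that, for a finite-volume hyperbolic manifold of odd dimension and a representation of $G$, the topological and analytic $L^2$-torsions agree. The analytic $L^2$-torsion is computed in \cite[Section 5]{BV} and in \cite{MP1,MP2}. In the notation of \cite[Section 2]{MP1}, it is a fixed nonzero multiple of $\operatorname{vol}(M)\sum_k(-1)^k\int_0^{l_k}P_{\sigma_k}(x)\,dx$. Up to a fixed nonzero factor, the Plancherel polynomial $P_{\sigma_k}(x)$ is Weyl's dimension polynomial evaluated at the shifted weight $(x,l_0,\dots,\widehat{l_k},\dots,l_m)$. This value is $(-1)^k\dim V_\lambda\cdot L_k(x)$.

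Write $\overline w(\lambda)=2S(V_\lambda)/\dim V_\lambda$ for the mean absolute value of the weights of $V_\lambda$.

\begin{lemma}\label{rays}\textup{(The two rays lemma)}
Let the integer $a$ tend to infinity.
\begin{enumerate}
\item For $\lambda=(a,1,\dots,1)$, both $I(\lambda)/a$ and $\overline w(\lambda)/a$ tend to $1/(2m+1)$.
\item For $\lambda=(a,a,\dots,a)$, we have $I(\lambda)/a\to1$ and $\limsup\overline w(\lambda)/a\leq1/\sqrt{2m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $l_0=a+m$ and the other $l_k$ are fixed. The terms of $I(\lambda)$ with $k\geq1$ are bounded, and the term with $k=0$ is $l_0/(2m+1)+O(1)$.

We turn to the weights. In the enveloping algebra, $H^s$ is the sum of a central element of degree at most $s$ and a linear combination of commutators. By the Harish-Chandra isomorphism, $\trace V_\lambda(H)^s/\dim V_\lambda$ is therefore a polynomial in $\lambda$ of degree at most $s$. So the weights divided by $a$ have the same limiting moments for $(a,1,\dots,1)$ as for $(a,0,\dots,0)$. They lie in $[-1,1]$, so they have the same limiting distribution.

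The representation $V_{(a,0,\dots,0)}$ is the degree $a$ part of
$$\BC[x,y,z_1,\dots,z_{2m}]/(xy+z_1^2+\dots+z_{2m}^2),$$
where $x$, $y$ and the $z_i$ have weights $1$, $-1$ and $0$. A basis is given by the monomials in which $z_{2m}$ has exponent $0$ or $1$. The other $2m+1$ exponents, divided by $a$, become equidistributed in the simplex $\{s_i\geq0,\ s_1+\dots+s_{2m+1}=1\}$, and the weight divided by $a$ is $s_1-s_2$. The mean of $s_1+s_2$ is $2/(2m+1)$. Given $s_1+s_2$, the variable $|s_1-s_2|$ is uniform on $[0,s_1+s_2]$. So its mean is $1/(2m+1)$.

(2) The $L_k$ are the Lagrange interpolation polynomials in the variable $x^2$, so $\sum_kL_k=1$. Hence
$$I(\lambda)=a+\sum_k\int_a^{l_k}L_k(x)\,dx .$$
The $l_k$ are the integers in $[a,a+m]$, and each $L_k$ is bounded on this interval independently of $a$. So $I(\lambda)=a+O(1)$.

The mean square of the weights is the Casimir eigenvalue divided by $\dim G$, that is,
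$$\frac{\sum_k\big(l_k^2-(m-k)^2\big)}{(m+1)(2m+1)}=\frac{a^2}{2m+1}+O(a).$$
The bound on $\overline w(\lambda)$ follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{theorem3}]
Suppose that a good prime $\fp$ is cyclotomic. By Lemmas \ref{proportional} and \ref{approx}, the numbers $\kappa_n$ converge to a limit $\kappa$, and
$$\tor^{(2)}(V_\lambda)=r\dim V_\lambda+\kappa\,S(V_\lambda)$$
for every $\lambda$ with $\lambda_m\geq1$. By Theorem \ref{formula}, there are constants $r'$ and $\kappa'$ such that
$$I(\lambda)=r'+\kappa'\,\overline w(\lambda)$$
for all these $\lambda$. Part (1) of Lemma \ref{rays} gives $\kappa'=1$. Part (2) then gives $1\leq1/\sqrt{2m+1}$, which is false. So no good prime is cyclotomic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
Take $n$, $W$ and $\alpha$ from Theorem \ref{theorem3}, and set $\pi'=\pi\cap\Gamma_n$. Then $\alpha$ is an eigenvalue of $t$ on $H^i(\pi;W)$ for some $i$. The restriction map
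$$H^i(\pi;W)\to H^i(\pi';W)=H^i(\pi';\BC)\otimes W$$
is injective and $t$-equivariant, and $t$ has finite order on $W$. So $t$ has an eigenvalue on $H^i(\pi';\BC)$ that is not a root of unity. The same holds on the dual space $H_i(\pi';\BC)$.

Let $M'$ be the finite cover of $M$ with fundamental group $\pi'\rtimes\langle t\rangle$. Its $i$-th Alexander module $H_i(\pi';\BZ)$ is a finitely generated torsion module over $\BZ[t^{\pm1}]$. The order of this module is an integer Laurent polynomial with a nonzero root that is not a root of unity. By Kronecker's theorem, its logarithmic Mahler measure is positive. By \cite{Le}, this measure equals $\limsup_k\frac1k\log|H_i(M'_k;\BZ)_{\mathrm{tors}}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
The fiber $F$ is compact and aspherical, so $\pi=\pi_1(F)$ is of type $FP(\BQ)$. Take $n$ from Theorem \ref{theorem2}. The group $\pi_1(F_n)=\pi\cap\Gamma_n$ is normal in $\Gamma$, so $f$ has a lift to $F_n$ that induces conjugation by $t^{\pm1}$. This lift has an eigenvalue on some $H_i(F_n;\BC)$ that is not a root of unity. It acts by an automorphism on the finitely generated group $H_i(F_n;\BZ)$, so its characteristic polynomial is monic and integral, with nonzero roots. By Kronecker's theorem, one of these roots has modulus greater than $1$.
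\end{proof}

\end{document}
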